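\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[left=2.7cm,right=2.7cm,top=3cm,bottom=2.8cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\RHom}{\mathrm{RHom}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\Hdg}{\mathrm{Hdg}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\DGr}{\mathcal{DG}r}
\newcommand{\RR}{\mathscr{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\dtimes}{\otimes^{\mathrm{L}}}

\numberwithin{equation}{section}
\theoremstyle{plain}
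\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{construction}[equation]{Construction}
\newtheorem{remark}[equation]{Remark}

\title{On Direct Summands of de Rham--Witt Cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the direct summands of the de Rham--Witt cohomology of smooth projective varieties over an algebraically closed field of characteristic $p\geqslant 11$. A bounded coherent complex is a summand of the reduced cohomology of such a variety if and only if its Hodge numbers lie in the first quadrant minus the origin. No twist or shift is needed. In particular, every domino occurs on a fourfold, and every $F$-crystal with Hodge slopes in $[0,n]$ occurs in the $n$-th crystalline cohomology of an $(n+1)$-fold.
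\end{abstract}

\tableofcontents

\section{Introduction}

Illusie's de Rham--Witt complex \cite{Ill} attaches to a smooth proper variety $X$ in characteristic $p$ a complex $W\Omega(X)=\RG(X,W\Omega^\bullet_X)$ of graded modules over the Cartier--Dieudonn\'e--Raynaud ring $\RR$. By the work of Illusie--Raynaud \cite{IR} and Ekedahl \cite{Ek1,Ek2,Ek3}, this complex is coherent and carries the same information as the $F$-gauge of $X$. It determines crystalline cohomology with its Frobenius, Hodge cohomology, the dominoes, and the slope and Hodge--de Rham spectral sequences.

One would like to know how much of the category of coherent complexes comes from geometry. This question has been approached one phenomenon at a time, beginning with Serre's counterexample to Hodge symmetry \cite{Se}. Recently Li and Yang \cite{LY} used the stack $B\alpha_p$ to construct a fourfold with asymmetric Hodge--Witt numbers, and Cheng \cite{Ch} showed that any Hodge--de Rham differential which is not trivially zero is nonzero for some variety. Meanwhile Zhang \cite{Zh} has shown how rich the algebra is: even for dominoes, a list of the indecomposable objects is not to be expected.

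There is one obvious constraint. A coherent complex $M$ has Hodge numbers $h^{i,j}(M)$, which for $W\Omega(X)$ are those of $X$. Call a bounded coherent complex \emph{admissible} if
\[
h^{i,j}(M)=0\qquad\text{unless } i\geqslant 0,\ j\geqslant 0 \text{ and } (i,j)\neq(0,0).
\]
Every direct summand of the reduced cohomology $W\Omega(X)/W$ is admissible. We prove the converse.

\begin{theorem}\label{main}
Let $k$ be an algebraically closed field of characteristic $p$, let $n\geqslant 2$, and let $M$ be an admissible complex with $h^{i,j}(M)=0$ for $i+j\geqslant n$. Assume that $p\geqslant 11$, or that $p\geqslant\max(5,n)$. Then $M$ is a direct summand of $W\Omega(X)/W$ for a smooth projective variety $X$ of dimension $n$ over $k$.

In particular, for $p\geqslant 11$ the direct summands of the reduced de Rham--Witt cohomology of smooth projective varieties are exactly the admissible complexes.
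\end{theorem}

\begin{corollary}\label{cor}
Let $k$ be algebraically closed of characteristic $p$, and let $i\geqslant0$, $j\geqslant 2$, $n\geqslant1$.
\begin{enumerate}
\item If $p\geqslant 11$, every coherent $\RR$-module in gradings $\geqslant 0$ is a direct summand of $\HH^j(W\Omega(X))$ for a smooth projective variety $X$.
\item If $p\geqslant 5$, every domino is a direct summand of the domino of $d\colon\HH^j(X,W\Omega^i_X)\to\HH^j(X,W\Omega^{i+1}_X)$ for a smooth projective variety $X$ of dimension $i+j+2$.
\item If $p\geqslant 11$, every $F$-crystal with Hodge slopes in $[0,n]$ is a direct summand of $\HH^n_{\mathrm{crys}}(X/W)$ for a smooth projective variety $X$ of dimension $n+1$.
\end{enumerate}
\end{corollary}

Part (3) contrasts with Hodge theory, where Griffiths transversality prevents most Hodge structures of higher weight from being geometric. Our theorem does not control the complementary summand, and it does not decide which complexes occur in the middle degree of a variety. We do not know whether it holds for $p\leqslant 3$, or for $p\in\{5,7\}$ and $n>p$.

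Following Serre, Antieau--Bhatt--Mathew \cite{ABM} and Li--Yang, we construct a stack and then approximate it. Our stack is assembled from Eilenberg--MacLane stacks, in the way a space is built from a Sullivan model. The difficulty is that Dieudonn\'e theory only accounts for the columns $i=0,1$ of the Hodge table, whereas a Tate twist moves the table diagonally. We use instead the ``circle'' $B\Z_p(1)$, whose reduced cohomology lies in Hodge bidegree $(1,0)$. Multiplying by it moves the table one column to the right, and a twisted form of the finite Witt group $W_m[F^m]$ over it creates the domino which joins the new column to the old ones. The idea of viewing $d$ as a circle action is familiar from topological Cartier modules \cite{AN}.

The sections are organized as follows. Section~\ref{s:R} contains vanishing results for coherent complexes and a study of certain standard dominoes. In Section~\ref{s:cells} we decompose any admissible complex into cells, so that each cell depends only on cells of nearby degree. Section~\ref{s:stacks} extends the approximation theorem of \cite{ABM} to the higher stacks that we need. In Section~\ref{s:real} we attach the cells geometrically. This produces $M$ up to error terms coming from $p$-fold products. Such terms need not split off in general (compare \cite{Pe}), and we split them off using the locality of the cell structure.

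\subsection*{Notation and conventions}
Throughout, $k$ is algebraically closed of characteristic $p\geqslant5$ and $W=W(k)$. Varieties are connected. We use the $\infty$-category $\DGr(\RR)$ of \cite{LY} and its coherent subcategories $\DGr_c^{b}$, $\DGr_c^{\pm}$. The grading $i$ piece of $M$ is $M^i$, and $\HH^n(M(a)[b])^i=\HH^{n+b}(M)^{i+a}$. Quotients of complexes, such as $M^0/V^m$, are derived. We put $\HH^{i,j}(M)=\HH^j(\RR_1\dtimes_\RR M)^i$, where $\RR_m=\RR/(V^m\RR+dV^m\RR)$; its dimension is $h^{i,j}(M)$. The \emph{Hodge degrees} of $M$ are the integers $i+j$ with $\HH^{i,j}(M)\ne0$.

We call $M$ \emph{effective} if it is complete and $M^i=0$ for $i<0$. Admissible complexes are effective, and they are stable under fibres, extensions and summands. A \emph{Dieudonn\'e module} is a coherent module concentrated in grading $0$, and $\D(\alpha_p)=\RR^0/(F,V)$.

\section{Coherent $\RR$-complexes}\label{s:R}

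\subsection{Vanishing results}
We use the following results of Illusie--Raynaud and Ekedahl. Their $\infty$-categorical and unbounded forms are in \cite[\S\S2--3]{LY}.

\begin{enumerate}
\item[(R1)] The complex $(\RR_m\dtimes_\RR M)^i$ is the totalization of
\[
M^{i-1}\xrightarrow{(F^m,\,-F^md)}M^{i-1}\oplus M^i\xrightarrow{(dV^m,\,V^m)}M^i,
\]
placed in degrees $-2,-1,0$ \cite[I.3.2]{IR}.
\item[(R2)] The functor $\RR_1\dtimes_\RR-$ is symmetric monoidal for the completed star product $\star$, and is conservative on complete complexes whose gradings are bounded below. If $M$ is bounded above and has Hodge degrees $\leqslant r-2$, then $\HH^j(\RR_m\dtimes_\RR M)^i=0$ for $i+j=r$ and all $m$ \cite[I.1.1]{Ek2}.
\item[(R3)] Ekedahl's duality $D$ is an anti-equivalence between $\DGr_c^+$ and $\DGr_c^-$, with $\HH^{i,j}(DM)$ dual to $\HH^{-i,-j}(M)$. Every $M\in\DGr^b_c$ is dualizable with dual $DM$. The elementary dominoes satisfy $DU_t\cong U_{-t}(2)[-2]$. See \cite[IV]{Ek1} and \cite[III.1]{Ek2}.
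\item[(R4)] For coprime $a\geqslant1$, $b\geqslant0$, let $P_{a,b}=\RR^0/\RR^0(F^a-V^b)$, so that $P_{1,0}=W$. For complete $M$ we have $\RHom(P_{a,b},M)=\fib(F^a-V^b\mid M^0)$ \cite[III.1.5]{Ek2}.
\end{enumerate}

By d\'evissage, $F-1$ is surjective on every graded piece of a coherent module. By Dieudonn\'e--Manin, every Dieudonn\'e module lies in the thick subcategory generated by the $P_{a,b}$.

\begin{lemma}\label{level one}
Let $M$ be effective, and let $P$ be a bounded complex of Dieudonn\'e modules.
\begin{enumerate}
\item We have $\RHom(M,P)=\RHom_{\RR^0}(M^0,P)$ and $\RHom(P,M)=\RHom_{\RR^0}(P,M^0)$.
\item We have $\RHom(\RR^0/(F^e,V^m),M)[1]=\fib(F^e\mid M^0/V^m)$.
\item If $M\in\DGr^b_c$, then $M=M_{\mathrm{et}}\oplus M_{\mathrm{nil}}$, where $M_{\mathrm{et}}$ is a sum of cohomological shifts of $W$ and of modules $W/p^r$, and $F$ is topologically nilpotent on the cohomology of $M^0_{\mathrm{nil}}$.
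\end{enumerate}
\end{lemma}

\begin{proof}
The first formula in (1) holds for any target concentrated in grading $0$, as one sees by resolving $M$ by sums of $\RR(-i)$ with $i\geqslant0$. The second reduces to $P=P_{a,b}$, where it is (R4). Part (2) follows from (1) and the Koszul resolution.

For (3), put $M_{\mathrm{et}}=W\dtimes_{\Z_p}\RHom(W,M)$. By (R4), the evaluation map identifies its cohomology with the part of the cohomology of $M^0$ on which $F$ is bijective. Let $M_{\mathrm{nil}}$ be the cone. Then $M^0_{\mathrm{nil}}$ lies in the thick subcategory generated by $k[[V]]$ and the $P_{a,b}$ with $b\geqslant1$. Since $F$ and $F^a-V^b$ are bijective on $W$, part (1) gives $\RHom(M_{\mathrm{nil}},W)=0$. So the triangle splits.
\end{proof}

\begin{lemma}\label{gap}
If $M\in\DGr_c^b$ has Hodge degrees $\leqslant r$ and $C\in\DGr_c^+$ has Hodge degrees $\geqslant r+2$, then $\Hom(C,M)=0$.
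\end{lemma}

\begin{proof}
By (R3), $\Hom(C,M)=\Hom(W,B)$, where $B=M\star DC$ lies in $\DGr_c^-$ and has Hodge degrees $\leqslant-2$. By (R2) and the Mittag-Leffler condition, $\HH^0(B)^0=0$. Since $F-1$ is surjective on $\HH^{-1}(B)^0$, we conclude by (R4).
\end{proof}

\subsection{Standard dominoes}

\begin{construction}
Let $O_m=W_m((V))$ be the ring of twisted Laurent series. Let $A_m\subset O_m$ be the closed subring generated by $W_m$, $V$ and $pV^{-1}$, so that $A_m=\widehat\RR^0/\widehat\RR^0F^m$. Let $B_m$ be the subring generated by $W_m$, $V^{-1}$ and $pV$. For $l\in\Z$ put
\[
K_{m,l}=\bigl(A_m\xrightarrow{\ d\ }O_m/B_mV^{-m-l}\bigr),\qquad K_m=K_{m,0}.
\]
Here $d$ is the natural map, and $(F,V)$ act by left multiplication by $(pV^{-1},V)$ in grading $0$ and by $(V^{-1},pV)$ in grading $1$. The filtration by the ideals $p^rO_m$, $0\leqslant r<m$, has graded pieces $U_{2r+1-m-l}$. Thus $K_{m,l}$ is a domino, and $K_1=U_0$. These are the distinguished dominoes of \cite[Theorem B]{Zh}.
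\end{construction}

\begin{lemma}\label{corep}
For $l\geqslant0$ and $M$ complete, $\RHom(K_{m,l},M)$ is the totalization of
\[
M^0\xrightarrow{(F^m,\,-F^{m+l}d)}M^0\oplus M^1\xrightarrow{(F^ldV^m,\,V^m)}M^1,
\]
placed in degrees $0,1,2$. In particular,
\begin{equation}\label{Km}
\RHom(K_m[-2],M)=(\RR_m\dtimes_\RR M)^1.
\end{equation}
The nonzero Hodge numbers of $K_m[-2]$ are $h^{1,0}=h^{2,0}=h^{0,2}=h^{1,2}=m$.
\end{lemma}

\begin{proof}
The displayed complex is corepresented by a complex $\RR(-1)\to\RR\oplus\RR(-1)\to\RR$ of right multiplications. Identify $\RR^1$ with $W[V^{\pm1}]$ by $dV^r\mapsto V^r$ and $F^rd\mapsto V^{-r}$. Then $\RR^0d$ becomes $B=W[V^{-1},pV]$. Since $B\cap p^mW[V^{\pm1}]=B(pV)^m$, this complex resolves the submodule of $K_{m,l}$ consisting of Laurent polynomials. The quotient of $K_{m,l}$ by this submodule is $O_m/W_m[V^{\pm1}]$ in both gradings. On it, $d$ is bijective, $V$ is bijective in grading $0$, and $F$ is bijective in grading $1$. By (R1) and (R2) its completion is zero. This proves the first assertion, and \eqref{Km} follows from (R1).

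Finally, $\RR_1=k[F]\oplus k[F]d$. Right multiplication by $F$ is injective with one-dimensional cokernel on the first summand, and is zero on the second. Right multiplication by $V$ is zero on the first, and is surjective with one-dimensional kernel on the second. Tensoring the resolution with $\RR_1$ now gives the Hodge numbers.
\end{proof}

\begin{lemma}\label{row}
Let $C\in\DGr_c^+$ be effective, with $\HH^{i,j}(C)=0$ for $j<0$.
\begin{enumerate}
\item We have $\Hom(U[-j],C)=0$ for every domino $U$ and every $j\leqslant1$.
\item For $j\leqslant2$, the surjection $U_0\to\D(\alpha_p)$ induces an injection $\Hom(\D(\alpha_p)[-j],C)\to\HH^{1,j-2}(C)$.
\item The operator $F$ is injective on $\HH^{0,0}(C)$. If $\HH^{1,0}(C)=0$, it is injective on $\HH^{0,1}(C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A nonzero coherent module $Q$ has $\RR_1\otimes_\RR Q\neq0$. Applied to the top cohomology of $DC$, this shows that $DC$ lies in cohomological degrees $\leqslant0$. By (R3), $D(U[-j])$ lies in degree $2-j\geqslant1$, which gives (1). The kernel of $U_0\to\D(\alpha_p)$ is $U_{-1}$, so (2) follows from (1) and \eqref{Km}. Part (3) follows from (2) and Lemma~\ref{level one}(2).
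\end{proof}

The next two propositions compare an arbitrary complex with standard dominoes up to isogeny. For related results on a single domino, see \cite[Theorem C]{Zh}.

\begin{proposition}\label{into}
Let $M\in\DGr_c^b$ be effective. There is a finite sum $L=\bigoplus_sK_{m_s,l_s}[-j_s]$ and a map $L\to M$ such that each $\HH^j(L)^0\to\HH^j(M)^0$ is injective, with image of finite colength in the $p$-power torsion submodule.
\end{proposition}

\begin{proof}
Fix $j$ and put $Q=\HH^j(M)$. After inverting $V$, the module $Q^0_{\mathrm{tors}}$ has finite length over some $O_r$, so it is a direct sum of modules $O_m$. Clearing denominators, we find $x_s\in Q^0$ with $F^{m_s}x_s=0$ such that $\bigoplus A_{m_s}\to Q^0_{\mathrm{tors}}$ is injective with cokernel of finite length. We may replace $x_s$ by $\phi x_s$ with $\phi\in1+VW[V]$, or by $x_s+V^ry$ with $p^{m_s}y=0$ and $r$ large, since either change composes this map with an automorphism of its source. It suffices to show that, after such changes, $x=x_s$ is the image of $1$ under a map $K_{m,l}[-j]\to M$, where $m=m_s$.

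For a domino $U$ the map $d\colon U^0\to U^1[F^{-1}]$ is surjective, by d\'evissage to the $U_t$. Hence so is $dV^r=F^{-r}d$. Applying this to the domino of the coherent module $Q[p^m]$, we may arrange that $dx=0$ in $Q^1[F^{-1}]$.

Let $\Gamma=\fib(d\colon M^0\to M^1[F^{-1}])$. This is a complex of $\RR^0$-modules, where $(F,V)$ act on the second term by $(pF,F^{-1})$. By Lemma~\ref{corep},
\[
\varinjlim\nolimits_l\RHom(K_{m,l},M)=\fib(F^m\mid\Gamma).
\]
So we must lift $x$ to a class in $\HH^j(\Gamma)$ killed by $F^m$. Choose any lift $\widetilde x$. Then $F^m\widetilde x$ lies in the cokernel $Q'$ of $\HH^{j-1}(M)^0\to\HH^{j-1}(M)^1[F^{-1}]$. By the surjectivity just noted, $Q'$ is obtained by inverting $F$ on the c\oe ur of $\HH^{j-1}(M)^1$, which is finitely generated over $W$. Thus, for the new action, $Q'/F^mQ'=Q'/p^mQ'$ has finite length and $V$ is bijective on it. Each of its elements is therefore killed by an element of $1+VW[V]$. After multiplying $\widetilde x$ by a suitable element of $1+VW[V]$, we can correct it by an element of $Q'$ so that $F^m\widetilde x=0$.
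\end{proof}

\begin{proposition}\label{kill}
Let $L=\bigoplus_sK_{m_s,l_s}[-j_s]$, and let $C\in\DGr_c^b$ be concentrated in gradings $\geqslant1$. Any map $C\to L[1]$ is killed by a map $L\to\bigoplus_sK_{m_s,l'_s}[-j_s]$, with all $l'_s\leqslant0$, which is an isomorphism in grading $0$.
\end{proposition}

\begin{proof}
We may treat each summand separately. Put $\Lambda=W_m[V^{\pm1}]$ and $\Phi=1+VW_m[V]$. If $\psi_1,\dots,\psi_r\in\Lambda$ are nonzero modulo $p$, then $\bigoplus\Lambda/\psi_i\Lambda$ has finite length over $W$, and $V$ acts bijectively on it on the right. So each of its elements is killed by an element of $\Phi$. This has two consequences. First, $O'_m=\bigcup_{\phi\in\Phi}\Lambda\phi^{-1}$ is the filtered union of the left $B_m$-modules $B'=B_mV^{-m-l'}\phi^{-1}$ with $l'\leqslant0$. Second, left multiplication by any $\psi\in\Lambda$ which is nonzero modulo $p$ is bijective on $O'_m$, hence on $O_m/O'_m$.

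For $B'$ large, $K'=(A_m\to O_m/B')$ is a quotient of $K_{m,l}$. Right multiplication by the unit $\phi$ of $A_m$ identifies it with $K_{m,l'}$. It remains to see that the colimit of
\[
\RHom(C,K')=\RHom_{\RR^0}(C^1,O_m/B')
\]
over $B'$ is zero. The complex $C^1$ lies in the thick subcategory generated by the $P_{a,b}$ and $k[[V]]$. As $V$ is nilpotent on the target, we may replace $k[[V]]$ by $\RR^0/\RR^0F$. For these generators the colimit is the fibre of $V^{-a}-p^bV^b$ or of $V^{-1}$ on $O_m/O'_m$, which is zero.
\end{proof}

\section{Cell structures on $\RR$-complexes}\label{s:cells}

\begin{definition}
A \emph{cell of twist} $a\geqslant0$ is a complex $N(-a)$, where $N$ is of one of the following types:
\begin{enumerate}
\item[(a)] $P[-j]$ with $P$ a torsion-free Dieudonn\'e module and $j\geqslant1$; or $(W/p^r)[-j]$ with $j\geqslant2$; or $W(-1)$;
\item[(b)] $\D(\alpha_p)[-j]$ with $j\geqslant2$;
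\item[(c)] $(W/p)(-1)[-1]$;
\item[(d)] $K_m[-j]$ with $j\geqslant2$.
\end{enumerate}
The \emph{position} $\pi$ of a cell is the sum of its lowest grading and its cohomological degree.
\end{definition}

Cells are admissible. Their Hodge degrees lie in $[\pi-1,\pi]$, except for type (d), where they lie in $[\pi-1,\pi+1]$.

\begin{definition}\label{cell structure}
A \emph{cell structure} on $M$ consists of a finite poset $I$ and a functor $J\mapsto M_J$ on the lower sets of $I$. We require that $M_\emptyset=0$ and $M_I=M$, that unions go to pushouts, and that each $N_c=M_{\leqslant c}/M_{<c}$ is a cell of specified type and twist. We also require, whenever $c'<c$, that:
\begin{enumerate}
\item $c$ is not of type (a), and the twist of $c'$ is at least that of $c$, with strict inequality if $c$ is of type (d);
\item $|\pi(c')-\pi(c)|\leqslant2$, and $\pi(c')\geqslant\pi(c)$ if $c$ is of type (d).
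\end{enumerate}
\end{definition}

\begin{remark}\label{attach}
Let $M'\to M\to N$ be a triangle, where $M'$ has a cell structure and $N$ is a cell. If the attaching map $N[-1]\to M'$ lifts to $M'_J$, we can extend the functor to $M$ by adding one element lying above exactly $J$. A lift exists if $J$ contains every $c$ with $\Hom(N[-1],N_c)\neq0$. If $N$ is an iterated extension of cells, we add a chain above $J$ in the same way. If $N$ is a direct sum, we treat the summands independently.
\end{remark}

\begin{theorem}\label{cells}
Every admissible complex $M$ has a cell structure. Given finitely many classes in groups $\HH^j(M^0/V^m)$, we may choose it so that each such class comes from a subcomplex $M_J$ all of whose cells have position $j$ or $j+1$.
\end{theorem}

\begin{proof}
We argue by induction on the largest grading $g$ of $M$. The complex $M_{\mathrm{et}}$ is a sum of cells of type (a), and both assertions hold for it. So assume $M=M_{\mathrm{nil}}$. Call a complex \emph{small} if it is concentrated in grading $0$ and in cohomological degrees $\geqslant2$, with total cohomology of finite length on which $F$ and $V$ are nilpotent. Small complexes are admissible.

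\smallskip\noindent\emph{Step 1: separating the dominoes.}
Admissibility implies that $\HH^j(M)^0=0$ for $j\leqslant0$ and that $V$ is injective on $P_1=\HH^1(M)^0$. Take $L\to M$ as in Proposition~\ref{into}. By Lemma~\ref{row}(1), all $j_s\geqslant2$. Hence $P_1$ is a torsion-free Dieudonn\'e module. For $j\geqslant2$, use (R4) to choose a sum $P_j$ of modules $P_{a,b}$ and a map $P_j[-j]\to M$ inducing an isomorphism onto $\HH^j(M)^0[1/p]$ after inverting $p$. Put $P=\bigoplus_{j\geqslant1}P_j[-j]$, which maps to $M$ by Lemma~\ref{level one}(1).

The cone $C$ of $P\oplus L\to M$ has small quotient $C^0$. The fibre of $M\to C^0$ is an extension of the coherent complex $C^{\geqslant1}=\fib(C\to C^0)$ by $P\oplus L$. By Lemma~\ref{level one}(1) it equals $P\oplus M_1$, where $M_1$ is an extension of $C^{\geqslant1}$ by $L$. Proposition~\ref{kill} gives a map $M_1\to L'=\bigoplus K_{m_s,l'_s}[-j_s]$ which is an isomorphism in grading $0$. Right multiplication by the $V^{-l'_s}$ gives a map
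\[
K=\bigoplus\nolimits_sK_{m_s}[-j_s]\longrightarrow L'
\]
with small cone. Put $M_2=M_1\times_{L'}K$. This complex is admissible, and we have a triangle
\[
M'(-1)\to M_2\to K
\]
with $M'$ in gradings $[0,g-1]$. The map $P\oplus M_2\to M$ is injective on cohomology in grading $0$ and has small cone. If $g=0$ then $M_2=0$, and we skip Step 2.

\smallskip\noindent\emph{Step 2: a cell structure on $M_2$.}
We have $\HH^{i,j}(M')=0$ for $j<0$, so $M'_{\mathrm{nil}}$ is admissible by Lemma~\ref{row}(3). Hence $M'$ is the sum of an admissible complex, copies of $W$, and complexes $(W/p^r)[-1]$. By \eqref{Km}, the attaching map $K[-1]\to M'(-1)$ amounts to classes in the groups $\HH^{j_s-1}(M'^0/V^{m_s})$. Since $j_s\geqslant2$, their components in the copies of $W$ vanish. So these copies split off from $M_2$ as cells $W(-1)$, and we set them aside.

Choose $e\geqslant\max m_s$. The components in $(W/p^r)[-1]$ are killed by the injection $p^e\colon W/p^r\to W/p^{r+e}$. The resulting map
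\[
M'(-1)\to Q=\bigoplus(W/p^{r+e})(-1)[-1]
\]
therefore extends to $M_2$. The fibre $M_3$ of $M_2\to Q$ lies in a triangle $M''(-1)\to M_3\to K$, where $M''$ is obtained from $M'$ by replacing each $(W/p^r)[-1]$ by $(W/p^e)[-2]$. Thus $M''$ is admissible.

Apply the induction hypothesis to $M''$ and to the attaching classes of this last triangle. After twisting, each $K_{m_s}[-j_s]$ is attached to a subcomplex of $M''(-1)$ whose cells have position $j_s$ or $j_s+1$. This is a cell structure on $M_3$.

The complex $Q$ is an iterated extension of cells of type (c) and position $2$. By (R4), a cell $N_c$ of $M_3$ with $\Hom(Q[-1],N_c)\ne0$ has cohomological degree $1$ or $2$ and has nonzero $F$-fixed vectors in grading $1$. It is therefore some $K_m[-2]$, or of type (a) and twist $1$. The lower set generated by these cells has positions in $\{2,3\}$. Remark~\ref{attach} gives a cell structure on $M_2$.

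\smallskip\noindent\emph{Step 3: the given classes.}
Let $Z_0$ be the $V$-power torsion submodule of $\HH^2(M)^0$. Pulling back the truncation $\tau^{\leqslant2}M^0$ gives a triangle $P_1[-1]\to B\to Z_0[-2]$ and a map $B\to M$. It induces isomorphisms $\HH^1(B/V^m)\cong\HH^1(M^0/V^m)$, and $B$ has a cell structure with positions $1$ and $2$. This takes care of the classes with $j=1$.

A class in $\HH^j(M^0/V^m)$ with $j\geqslant2$ is killed by some $F^e$. By Lemma~\ref{level one}(2), it comes from a map $(\RR^0/(F^e,V^m))[-j-1]\to M$. Let $Z$ be the sum of these sources, filtered by cells of type (b). Then
\[
M_4=B\oplus Z\oplus\bigoplus\nolimits_{j\geqslant2}P_j[-j]\oplus M_2
\]
has a cell structure in which the given classes arise as required. The cone $T$ of $M_4\to M$ is small. Indeed, in grading $0$ the map is bijective on $\HH^1$, and it is injective on $\HH^2$ because $P_2\oplus\HH^2(K)^0$ has no $V$-torsion.

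\smallskip\noindent\emph{Step 4: the remaining cells.}
We can represent $T$ by a bounded complex $T_2\to T_3\to\cdots$ of finite length modules with $F$ and $V$ nilpotent. To see this, note that
\[
T\cong\bigl(\RR^0[1/p]/(\RR^0[1/F]+\RR^0[1/V])\bigr)[-2]\dtimes_{\RR^0}T.
\]
Using a bounded projective resolution of $T$, we obtain a complex whose terms are unions of such modules. We then pass to a quasi-isomorphic finite subcomplex and truncate.

Let $T'_j\subset T_j$ be the cycles and put $T''_j=T_j/T'_j$. We attach first $\bigoplus T'_j[-j]$ and then $\bigoplus T''_j[-j]$, refining each summand into cells of type (b) and twist $0$.

By Lemma~\ref{level one}(2), a cell of $M_4$ receiving a nonzero map from $\D(\alpha_p)[-j-1]$ has twist $0$ and position in $[j-1,j+1]$. If it is of type (d), its position is at most $j$, since $V$ is injective on $K_m^0$. Going down from such a cell lowers the position by at most $1$ (inside $B$), or raises it by at most $1$ (below a cell of type (d)). So $T'_j[-j]$ is attached to a subcomplex with positions in $[j-2,j+1]$.

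Modulo $M_4$, the attaching map of $T''_j[-j]$ lands in $T'_{j+1}[-j-1]$. It therefore lifts to the subcomplex generated by the cells of $T'_{j+1}[-j-1]$ and the cells of $M_4$ just described. This subcomplex has positions in $[j-2,j+2]$. Both conditions of Definition~\ref{cell structure} hold.
\end{proof}

\section{Approximation of smooth stacks}\label{s:stacks}

We use the de Rham--Witt cohomology $W\Omega(\cZ)$ of a smooth geometric Artin stack, as defined in \cite[\S4]{LY}. It is effective, and $\RR_m\dtimes_\RR W\Omega(\cZ)=\RG(\cZ,W_m\Omega^\bullet)$. For the quasi-compact quasi-separated stacks considered below, it satisfies the K\"unneth formula, and it lies in $\DGr_c^+$ when the Hodge groups are finite-dimensional. Cohomology of group schemes is taken in the fppf topology.

\subsection{Elementary morphisms}
For a vector bundle $E$, put $\alpha_E=\ker(E\to F^*E)$ and
\[
\Hdg(\cZ,E)=\bigoplus\nolimits_i\RG(\cZ,E\otimes\wedge^i\mathbb L_\cZ)[-i].
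\]
A map is an \emph{$n$-equivalence for $E$} if the cone of the pullback on $\Hdg(-,E)$ lies in degrees $\geqslant n$.

\begin{definition}
A morphism of smooth stacks over $S$ is \emph{elementary} if it is a trivial $\Z/p^r$-gerbe, a $\mu_p$-gerbe, or a torsor under an Eilenberg--MacLane stack $K(\alpha_E,r)$, where $r\geqslant1$ and $E$ is a vector bundle on $S$.
\end{definition}

Let $\cK\to S$ be a finite product of stacks $K(\cG,r)$, with $r\geqslant1$ and $\cG$ a twisted form of a finite commutative $k$-group scheme. Let $\cH^b$ be its relative Hodge cohomology in total degree $b$, which is a vector bundle on $S$. Any $\cK$-torsor $f\colon\cZ\to\cB$ has the same relative Hodge cohomology sheaves, because quasi-coherent sheaves on $B\cK$ come from $S$. The transitivity triangle of cotangent complexes therefore filters the cone of $f^*\colon\Hdg(\cB,E)\to\Hdg(\cZ,E)$, naturally in $\cB$, with associated graded
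\begin{equation}\label{Leray}
\bigoplus\nolimits_{b\geqslant1}\Hdg(\cB,E\otimes\cH^b)[-b].
\end{equation}

\begin{proposition}\label{approx}
Let $\cZ\to A$ be a composite of elementary morphisms over a smooth projective variety $A$. Fix $n\geqslant2$ and finitely many vector bundles on $A$, including $\cO_A$. There is a smooth projective variety $X$ of dimension $n$ and a map $X\to\cZ\times B\G_m^h$, for some $h$, which is an $n$-equivalence for these bundles.
\end{proposition}

\begin{proof}
\emph{Step 1: lowering the degree of a torsor.}
Suppose that $\cZ\to A$ is a $K(\alpha_E,r)$-torsor. For $s\gg0$ there is an exact sequence of vector bundles $0\to E\to E_1\to E_2\to0$, with $E_1$ a sum of copies of $\cO(s)$. By Serre vanishing $\HH^{r+1}(A,\alpha_{E_1})=0$, so the class of $\cZ$ comes from $\HH^r(A,\alpha_{E_2})$. If $r=1$, the gerbe $\cZ$ is thus trivialized by a finite flat cover of $A$.

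If $r\geqslant2$, we get a $K(\alpha_{E_2},r-1)$-torsor $\cZ'\to A$ and a $K(\alpha_{E_1},r-1)$-torsor $\cZ'\to\cZ$. For the latter, the sheaves $\cH^b$ with $b\geqslant1$ are sums of bundles $\cO(-sw)$ with $w\geqslant1$, since $\G_m$ acts with positive weights on the reduced Hodge cohomology of $K(\alpha_p,r-1)$. Apply \eqref{Leray} to $\cZ'\to\cZ$ and then to $\cZ\to A$. In degrees $<n$, the cone is built from groups $\HH^i(A,E'(-sw))$ with $i<n$, where $E'$ runs over finitely many bundles independent of $s$. If $\dim A\geqslant n$, these vanish for $s\gg0$. So $\cZ'\to\cZ$ is an $n$-equivalence for the given bundles.

\smallskip\noindent\emph{Step 2: gerbes.}
Suppose that $\cZ\to A$ is an elementary gerbe or the identity. We adapt the proof of \cite[Theorem 1.2]{ABM}. There is a finite flat cover $T\to\cZ$ by a projective scheme: use Step 1 for $\alpha_E$, and the Frobenius of $A$ for $\mu_p$. The direct image $\mathcal V$ of $\cO_T$ restricts on each stabilizer to a multiple of the regular representation. Put $\bP=\bP(\mathcal V^{\oplus s})$. For $s\gg0$, the map $\bP\to\cZ\times B\G_m$ is an $n$-equivalence by the projective bundle formula. The stabilizers act generically freely on the fibres of some $\bP(\mathcal V^{\oplus s_0})$. Hence, for $s\gg0$, the locus in $\bP$ with nontrivial stabilizer has codimension $>n$.

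The coarse space of $\bP$ is projective; let $\mathcal A$ be an ample line bundle on it. By Bertini, $c=\dim\bP-n$ general sections of a high power $\mathcal A^u$ cut out a smooth projective scheme $X\subset\bP$ of dimension $n$ which avoids this locus. The conormal triangle and the Koszul resolution filter the cone of $\Hdg(\bP,E)\to\Hdg(X,E)$ by sums of complexes
\[
\RG(\bP,E\otimes\wedge^a\mathbb L_\bP\otimes\mathcal A^{-uw})[b-a],\qquad w\geqslant1,\quad 0\leqslant b\leqslant c,\quad a\geqslant0.
\]
The terms of the \v Cech nerve of $\bP\times_\cZ T\to\bP$ are projective and Cohen--Macaulay of pure dimension $\dim\bP$, and $\mathcal A$ is ample on them. Also $\wedge^a\mathbb L_\bP$ is perfect of Tor-amplitude $\geqslant0$. By duality and Serre vanishing, the displayed complexes with $a\leqslant n$ lie in degrees $\geqslant\dim\bP-c=n$ for $u\gg0$. These are the only ones occurring in gradings $\leqslant n$, and in higher gradings the cone lies in degrees $\geqslant n$ trivially. So $X\to\bP$ is an $n$-equivalence. In particular $X$ is connected.

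\smallskip\noindent\emph{Step 3: induction.}
Write $\cZ\to\cZ_1\to A$, with the first map elementary. By induction, choose $Y\to\cZ_1\times B\G_m^h$, with $Y$ of dimension $n$, which is an $n$-equivalence for all $E\otimes\cH^b$ with $E$ in the given set and $b\leqslant n$. By \eqref{Leray}, the map $\cZ\times_{\cZ_1}Y\to\cZ\times B\G_m^h$ is an $n$-equivalence for the given bundles. Now apply Step 1 repeatedly, and then Step 2, to $\cZ\times_{\cZ_1}Y\to Y$.
\end{proof}

\subsection{Towers}

\begin{definition}
Let $G$ be a $p$-divisible group over $k$, and let $\cY_{e_0}\to BG[p^{e_0}]$ be a composite of elementary morphisms. Its base changes $\cY_e$ along $p^{e-e_0}\colon BG[p^e]\to BG[p^{e_0}]$ form a pro-stack $\cY$, which we call a \emph{tower}. We let $W\Omega(\cY)$ be the completion of $\varinjlim_eW\Omega(\cY_e)$. The tower $(BG[p^e])_e$ is denoted $BT_pG$.
\end{definition}

Cohomology of a tower with coefficients in $W_m\Omega^i$ or in a finite group scheme means the colimit over $e$. Products of towers are towers, and they satisfy the K\"unneth formula.

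\begin{lemma}\label{tower}
For every tower $\cY$, the complex $W\Omega(\cY)$ is a direct summand of $W\Omega(\cZ)$, where $\cZ\to A$ is a composite of elementary morphisms over an abelian variety. In particular $W\Omega(\cY)\in\DGr_c^+$. If $\cY=BT_pG$, we may take $\cZ=A$.
\end{lemma}

\begin{proof}
By the solution of Manin's problem \cite{Ta}, $G\times G^\vee$ is isogenous, hence isomorphic, to the $p$-divisible group of an abelian variety $A$. As $\cY$ is a retract of $\cY\times BT_pG^\vee$, we may assume $G=A[p^\infty]$. Then $BG[p^e]=[A/A]$, where $A$ acts through $p^e$. Put $\cZ=\cY_{e_0}\times_{BG[p^{e_0}]}A$. Then $\cY_e=[\cZ/A]$ is presented by the stacks $A^r\times\cZ$, and the transition maps are multiplication by $p$ on $A^r$. This kills the reduced Hodge cohomology of $A^r$. So $W\Omega(\cY)\to W\Omega(\cZ)$ is an isomorphism on Hodge cohomology, hence an isomorphism by (R2). The Hodge groups of $\cZ$ are finite-dimensional by \eqref{Leray}.
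\end{proof}

Our circle is the tower $\bS=B\Z_p(1)=(B\mu_{p^e})_e$. Locally a $\mu_{p^m}$-torsor is given by $\tau^{p^m}=t$, and $\eta=d\log[t]\in W_m\Omega^1$ does not depend on the choice of $t$. The cotangent complex of $B\mu_{p^e}$ is $\cO\oplus\cO[-1]$, and the transition maps are the identity on the first summand and zero on the second. So for a representation $E$ of $\mu_{p^m}$ we have
\begin{equation}\label{circle}
\Hdg(\bS,E)=E^{\mu_{p^m}}\otimes(k\oplus k\eta),\qquad\eta\text{ of bidegree }(1,0).
\end{equation}
The classes $\eta$ are compatible and fixed by $F$. By (R4) and (R2), they give $W\Omega(\bS)=W\oplus W(-1)$. Similarly $W\Omega(B\Z_p)=W\oplus W[-1]$.

\section{Realization of $\RR$-complexes}\label{s:real}

\subsection{Weights}
Let $\Delta=\mu_{p-1}(\Z_p)$. It acts by scalars on any $p$-divisible group and on any finite commutative $p$-group scheme. Our towers will carry an action of $\Delta\times\Sigma$, where $\Sigma$ is an auxiliary product of groups of order $2$. We write $H(\cY)_w$ for the summand of $W\Omega(\cY)^\Sigma$ on which $\Delta$ acts by the $w$-th power of the standard character, and call $w$ the \emph{weight}. Since $\Delta\times\Sigma$ has order prime to $p$, an invariant cohomology class defines an equivariant torsor.

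\begin{definition}
Let $\delta\geqslant1$. A \emph{$\delta$-realization} of $M$ is a tower $\cY$ with such an action, having a fixed $k$-point, together with a map $M\to H(\cY)_1$, such that:
\begin{enumerate}
\item for $1\leqslant w\leqslant p-1$, the reduced part of $H(\cY)_w$ has Hodge degrees $\geqslant w$, and $\geqslant\delta+w-1$ if $w$ is odd;
\item the cone of $M\to H(\cY)_1$ has Hodge degrees $\geqslant\delta+p-1$.
\end{enumerate}
\end{definition}

A $\delta$-realization is also a $\delta'$-realization for $1\leqslant\delta'\leqslant\delta$. We shall often use the following observation: if a sum of at least two positive integers is congruent to $1$ modulo $p-1$, then it is at least $p$, and one of its terms is odd.

\begin{lemma}\label{basic}
\leavevmode
\begin{enumerate}
\item A product of $\delta$-realizations is a $\delta$-realization of the direct sum.
\item Let $\cY$ be a $\delta$-realization of $M$. Enlarge $\Sigma$ by an involution $\varepsilon$, acting by $-1\in\Delta$ on $\cY$ and by inversion on $\bS$ and $B\Z_p$. Then $\cY\times\bS$ and $\cY\times B\Z_p$ are $(\delta+1)$-realizations of $M(-1)$ and $M[-1]$ respectively.
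\item A cell of type {\rm(a)} with Hodge degrees $\geqslant\delta$ has a $\delta$-realization.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1), in which we take the product of the groups $\Sigma$, follows from the K\"unneth formula and the observation above. In (2), taking $\varepsilon$-invariants leaves $H(\cY)_w$ unchanged for even $w$, and twists or shifts it for odd $w$.

For (3), it suffices by (2) to give $1$-realizations of $W(-1)$, $(W/p^r)[-2]$ and $P[-1]$. For the first two, take $B\Z_p(1)$ and $B(\Z/p^r)$, with $\Delta$ acting by scalars. For the last, take $BT_pG$, where $G$ has no multiplicative part and has Dieudonn\'e module
\[
P=\varprojlim\nolimits_m\Hom(T_pG,W_m)=\HH^1(W\Omega(BT_pG))^0.
\]
By Lemma~\ref{tower} and the description of $W\Omega(A)$ in \cite[\S3.3]{LY}, the Hodge cohomology of $BT_pG$ is the exterior algebra on that of $P[-1]$. The $w$-th exterior power has degree $w$ and weight $w$.
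\end{proof}

\subsection{Eilenberg--MacLane stacks}

\begin{construction}\label{taut}
To each of the types (b), (c), (d) we attach a base $S$ with trivial $\Delta$-action, a finite group scheme $\cG$ over $S$, and a complex $N$. We also construct a map
\begin{equation}\label{class}
\RG(\cY,\cG)[1]\longrightarrow\RHom(N,W\Omega(\cY)),
\end{equation}
natural in smooth stacks or towers $\cY$ over $S$.

For type (b), take $S=\operatorname{Spec}k$, $\cG=\alpha_p$ and $N=\D(\alpha_p)[-2]$. For type (c), take $S=\operatorname{Spec}k$, $\cG=\mu_p$ and $N=(W/p)(-1)[-1]$. In these cases \eqref{class} is an isomorphism. It is given by Lemma~\ref{level one}(2) for (b), and by (R4) and Illusie's exact sequence for $1-F$ on $W\Omega^1$ \cite[I.5.7.2]{Ill} for (c). This remains true for towers. Indeed, $\RHom(\D(\alpha_p),-)$ and $\RHom(U_0,-)$ are computed from Hodge cohomology, and $(W/p)(-1)$ is the kernel of a surjection $U_{-1}\to U_0$ \cite[\S5]{LY}, so it lies in the thick subcategory generated by these two modules.

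For type (d), take $S=\bS$ and $N=K_m[-2]$. Let $\mathbb W^\pm$ be the twist of $W_m$ by the action of $\zeta\in\mu_{p^m}$ through multiplication by $[\zeta]^{\pm1}$. The $m$-th power of Frobenius is a surjection $\mathbb W^\pm\to W_m$ onto the untwisted group. Let $\cG^\pm$ be its kernel, and put $\cG=\cG^+\times\cG^-$. The involution $\varepsilon$ of $\bS$ exchanges the two factors. The group $\cG$ is an iterated extension of groups $\alpha_E$ with $E$ a line bundle, so $K(\cG,r)$-torsors are composites of elementary morphisms.

On a smooth scheme with a torsor $\tau^{p^m}=t$, the image of $\mathbb W^\pm$ in the \'etale sheaf $W_m\cO$ consists of the sections $[t]^{\mp1}F^mb$. Since $dF^m=p^mF^md$ vanishes in $W_m\Omega^1$, this image is killed by
\[
\omega^\pm\colon W_m\cO\to W_m\Omega^1,\qquad y\mapsto[t]^{\mp1}d([t]^{\pm1}y)=dy\pm y\eta.
\]
So $\omega^++\omega^-$ defines an $\varepsilon$-equivariant map $\RG(\cY,\cG)[1]\to\RG(\cY,W_m\Omega^1)$. By \eqref{Km}, this is the required map \eqref{class}.

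In each case, the universal class on $K(\cG,r)$ gives a \emph{tautological map} $N[1-r]\to H(K(\cG,r))_1$, where $\Sigma=\langle\varepsilon\rangle$ for type (d). These maps are compatible with looping.
\end{construction}

\begin{proposition}\label{EM}
Let $\cK=K(\cG,r)$ with $r\geqslant1$. For $b\geqslant1$ and $1\leqslant w\leqslant p-1$, the weight $w$ part of $\cH^b$ vanishes unless $b\geqslant r+w-1$. The cone of the tautological map has Hodge degrees $\geqslant r+p-1$.
\end{proposition}

\begin{proof}
The bar construction filters the reduced relative Hodge cohomology of $B\cK$ by the tensor powers $(\bigoplus_{b\geqslant1}\cH^b[-b])^{\otimes s}[-s]$, $s\geqslant1$. Suppose the proposition holds for $r$. Then its first assertion holds for $r+1$. Moreover, the fibre of the suspension $H(B\cK)_1\to H(\cK)_1[-1]$ involves only the terms with $s\geqslant2$, so it has Hodge degrees $\geqslant r+p$. This gives the second assertion for $r+1$. We may therefore assume $r=1$.

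The Hodge cohomology of $B\mu_p$ is free graded commutative on the form $\eta$ and the first Chern class, both of weight one \cite[\S4]{ABM}. These are the Hodge classes of the universal torsor and of its Bockstein. This settles type (c).

Next consider $W_m[F^m]$ with its $\G_m$-action. Both its coordinate ring and its group algebra have the form $k[z_0,\dots,z_{m-1}]/(z_i^{p^m})$, with $z_i$ homogeneous of degree $p^i$. The cotangent complex of its classifying stack is a two-term complex of trivial representations with zero differential. Hence the Hodge cohomology of this stack is free graded commutative on $m$ generators in each of four bidegrees (cf.\ \cite[Theorem 3.1]{To}):
\[
\begin{array}{c|cc}
\text{bidegrees}&(0,1)\text{ and }(1,1)&(1,0)\text{ and }(0,2)\\ \hline
\text{degrees for }\G_m&1,p,\dots,p^{m-1}&p^m,p^{m+1},\dots,p^{2m-1}.
\end{array}
\]
All generators have weight one for $\Delta$. This proves the first assertion for types (b) and (d). It also shows that, in degrees $<p$, only the generators contribute to weight one.

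For type (b), take $m=1$. The source of the tautological map has one class in each of the four bidegrees. The map is nonzero in bidegree $(0,1)$ by construction. It is nonzero in bidegree $(1,1)$ because $d$ sends the first generator to the second, and in bidegree $(1,0)$ by Lemma~\ref{row}(2). Its cone $C$ thus satisfies the hypothesis of Lemma~\ref{row} and has $\HH^{1,0}(C)=0$. The kernel in bidegree $(0,2)$ is $\HH^{0,1}(C)$. On it, $F$ is nilpotent, and is injective by Lemma~\ref{row}(3). So this kernel is zero, which settles type (b).

For type (d), the complex $H(B\cG)_1$ is the sum of $\Theta=W\Omega(B\cG^+)_1$ and a complex with Hodge degrees $\geqslant p$. By \eqref{circle}, the Hodge cohomology of $\Theta$ in degrees $<p$ has a basis consisting of the generators of bidegrees $(1,0)$ and $(0,2)$ and their products with $\eta$. There is no room for differentials, since $p\geqslant5$. By Lemma~\ref{corep}, it suffices to show that the map $f\colon K_m[-2]\to\Theta$ defined by $\omega=\omega^+(y)$ is bijective in these four bidegrees.

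The image of $f$ in bidegree $(1,0)$ contains the images of $F^s\omega$ in $\Omega^1$, for $0\leqslant s<m$. Over the base point of $\bS$, pull these forms back along $W_m\to BW_m[F^m]$. In Witt coordinates they become $\sum_{i\leqslant s}y_i^{p^{s-i}-1}dy_i$, which are linearly independent. So $f$ is bijective in bidegree $(1,0)$.

We have $\omega\eta=d\omega$. By \eqref{Km} and the naturality of $d$, the composite
\[
K_m(-1)[-2]\xrightarrow{\ f\ }\Theta(-1)\xrightarrow{\ \cdot\eta\ }\Theta
\]
therefore factors through $f$. So the image of $f$ on Hodge cohomology is stable under multiplication by $\eta$. In particular $f$ is bijective in bidegree $(2,0)$. As for type (b), Lemma~\ref{row}(3) applied to the cone now shows that $f$ is injective, hence bijective, in bidegree $(0,2)$. Multiplying by $\eta$ gives bidegree $(1,2)$.
\end{proof}

\subsection{Attaching cells}

\begin{proposition}\label{Hirsch}
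Let $M_1\to M\to N'$ be a triangle. Assume that $N'$ has Hodge degrees $\geqslant\delta$, that $\cB$ is a $\delta$-realization of $M_1$, and that one of the following holds:
\begin{enumerate}
\item $N'$ is a cell of type {\rm(b)} or {\rm(c)} and twist $0$;
\item $N'$ is a sum of cells of type {\rm(d)} and twist $0$, we have $M_1=M'(-1)$, and $\cB=\cY'\times\bS$ is obtained from a realization $\cY'$ of $M'$ as in Lemma~\ref{basic}(2).
\end{enumerate}
Then $M$ has a $\delta$-realization $\cY$, which is a torsor over $\cB$.
\end{proposition}

\begin{proof}
Each cell of $N'$ has the form $N[1-r]$ as in Construction~\ref{taut}, with $r\geqslant\delta$. Let $\cK$ be the product over $S$ of the corresponding stacks $K(\cG,r)$. We first construct an equivariant map $\cB\to B\cK$ over $S$ which pulls the tautological map back to $N'[-1]\to M_1\to H(\cB)_1$.

In case (1) this is immediate, because \eqref{class} is an isomorphism. In case (2), consider a summand $K_m[-r-1]$. By \eqref{Km}, its attaching map is a class in $\HH^r(M'^0/V^m)$. This gives a class $a\in\HH^r(\cY',W_m\cO)$ of weight one, and the map to $H(\cB)_1$ corresponds to $a\eta\in\HH^r(\cB,W_m\Omega^1)$. The pair $(a/2,-a/2)$ is $\varepsilon$-invariant, because $\varepsilon$ negates $a$ and exchanges the factors. Its coboundary in $\HH^{r+1}(\cB,\cG)$ defines the required map, since
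\[
\omega^+(a/2)+\omega^-(-a/2)=a\eta.
\]

Put $\cY=\cB\times_{B\cK}S$. Since $H(S)_1=0$, the defining square extends $M_1\to H(\cB)_1$ to a map $M\to H(\cY)_1$. Write $\cY'=\cB$ in case (1), so that $\cB=\cY'\times S$ in both cases. Over a fixed point of $\cY'$ the torsor $\cY$ is equivariantly trivial. In particular $\cY$ has a fixed point.

Let $Q_w$ be the cone of $H(\cB)_w\to H(\cY)_w$. By \eqref{Leray}, its Hodge cohomology is filtered by the $\Sigma$-invariant weight $w$ parts of
\[
\Hdg(\cY',\cO)\otimes\Hdg(S,\cH^b)[-b],\qquad b\geqslant1.
\]
By Proposition~\ref{EM}, these lie in degrees $\geqslant\delta+w-1$. This gives the first condition for a $\delta$-realization.

Restriction over the fixed point gives a map $Q_1\to H(\cK)_1$. Its fibre involves only the reduced part of $\Hdg(\cY',\cO)$, so it has Hodge degrees $\geqslant\delta+p-1$. The composite $N'\to H(B\cK)_1[1]\to Q_1\to H(\cK)_1$ is, up to sign, the tautological map of $\cK$. By Proposition~\ref{EM}, its cone has Hodge degrees $\geqslant\delta+p-1$. The same bound therefore holds for the cone of $N'\to Q_1$, and hence for the cone of $M\to H(\cY)_1$.
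\end{proof}

Fix a cell structure on $M$, indexed by $I$. For an upper set $U\subset I$, let $M\langle U\rangle=M/M_{I\setminus U}$ be the quotient whose cells are those of $U$.

\begin{proposition}\label{functorial}
There are towers $\cY_U$, functorial for inclusions of upper sets, and a natural transformation $M\langle U\rangle\to H(\cY_U)_1$, with the following property. If $\delta\geqslant1$ and all cells of $U$ have Hodge degrees $\geqslant\delta$, then $\cY_U$ is a $\delta$-realization of $M\langle U\rangle$.
\end{proposition}

\begin{proof}
First fix $U$. By Definition~\ref{cell structure}(1), its cells of twist $\geqslant a$ form a subcomplex $M_a(-a)$ of $M\langle U\rangle$. We construct a $\max(1,\delta-a)$-realization of $M_a$ by descending induction on $a$, starting with a point. The complex $M_a$ is obtained from $M_{a+1}(-1)$ by attaching the sum of its new cells of type (d), adding those of type (a) as direct summands, and attaching the others one at a time. These steps are carried out by Lemma~\ref{basic} and Proposition~\ref{Hirsch}.

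Now perform the same sequence of steps for all $U$ at once, as a diagram. Regard a cell $N_c$ as the diagram equal to $N_c$ if $c\in U$ and to $0$ otherwise. Its attaching map is then a map of diagrams. For type (a), the corresponding factor is a chosen realization if $c\in U$, and its fixed point otherwise. For the other types, the group is $\cG$ if $c\in U$, and is trivial otherwise. In Proposition~\ref{Hirsch}, the classifying map and the identification of its tautological class are obtained from the attaching map through natural maps of complexes, so they are compatible with base change and with zero maps. They therefore give maps of diagrams. The remaining operations are products, fibre products and cones, which are functorial. As the diagram is finite, all these maps are defined at a finite level of the towers.
\end{proof}

\subsection{The splitting}

\begin{theorem}\label{split}
Under the hypotheses of Theorem~\ref{main}, the complex $M$ is a direct summand of $W\Omega(\cY)$ for some tower $\cY$.
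\end{theorem}

\begin{proof}
Choose a cell structure by Theorem~\ref{cells}, and apply Proposition~\ref{functorial}. The cone $C\langle U\rangle$ of $M\langle U\rangle\to H(\cY_U)_1$ lies in $\DGr_c^+$ by Lemma~\ref{tower}. We show that $M\to H(\cY_I)_1$ has a retraction.

If $p\geqslant n$, then $C\langle I\rangle[-1]$ has Hodge degrees $\geqslant p+1\geqslant n+1$, while $M$ has Hodge degrees $\leqslant n-1$. The connecting map vanishes by Lemma~\ref{gap}.

Now let $p\geqslant11$. For $\nu\in\Z$, let $U_\nu$ be the upper set generated by the cells with position in $[4\nu,4\nu+3]$. By Definition~\ref{cell structure}(2), its cells have position in $[4\nu-2,4\nu+5]$, and those of type (d) have position $\leqslant4\nu+3$. So $U_\nu\cap U_{\nu'}=\emptyset$ for $|\nu-\nu'|\geqslant2$, and all cells of $U_\nu$ have Hodge degrees in $[4\nu-3,4\nu+5]$. Consider the zigzag
\[
\cdots\subset U_\nu\supset U_\nu\cap U_{\nu+1}\subset U_{\nu+1}\supset\cdots,
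\]
of which only finitely many terms are nonempty. Every cell lies in exactly one $U_\nu$ or in exactly two consecutive ones. Filtering by cells, we see that $M$ is the limit of the $M\langle U\rangle$ over this zigzag.

If $U,U'\subset U_\nu$, then $C\langle U\rangle$ has Hodge degrees $\geqslant(4\nu-3)+p-1\geqslant4\nu+7$, whereas $M\langle U'\rangle$ has Hodge degrees $\leqslant4\nu+5$. By Lemma~\ref{gap},
\[
\Hom(C\langle U\rangle[-1],M\langle U\rangle)=0\qquad\text{and}\qquad\Hom(C\langle U\rangle,M\langle U'\rangle)=0.
\]
The zigzag has no composable arrows. So these groups, taken over its vertices and its arrows respectively, are the only obstructions to the vanishing of $C\langle-\rangle[-1]\to M\langle-\rangle$ as a map of diagrams. We obtain a retraction of diagrams, and the composite
\[
H(\cY_I)_1\longrightarrow\lim H(\cY_U)_1\longrightarrow\lim M\langle U\rangle=M
\]
is the desired retraction.
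\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{split} and Lemma~\ref{tower}, $M$ is a direct summand of $W\Omega(\cZ)$ for a composite $\cZ\to A$ of elementary morphisms over an abelian variety. Take $X\to\cZ\times B\G_m^h$ as in Proposition~\ref{approx}. Then $M$ is a direct summand of $W\Omega(\cZ\times B\G_m^h)$, and the fibre of
\[
W\Omega(\cZ\times B\G_m^h)\longrightarrow W\Omega(X)
\]
lies in $\DGr_c^+$ and has Hodge degrees $\geqslant n+1$. By Lemma~\ref{gap}, the retraction onto $M$ factors through $W\Omega(X)=W\oplus W\Omega(X)/W$. Any composite $M\to W\to M$ is zero on Hodge cohomology, since $h^{0,0}(M)=0$. By (R2), the composite through $W\Omega(X)/W$ is therefore an automorphism of $M$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
If $Q$ is an effective coherent module and $j\geqslant2$, then $Q[-j]$ is admissible by (R1). This gives (1).

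If $U$ is a domino, then $U[-2]$ has Hodge degrees $\leqslant3$, so it occurs on a fourfold for $p\geqslant5$. The cohomology of an ordinary elliptic curve has direct summands $W(-1)$ and $W[-1]$. Taking the product with $i+j-2$ such curves gives the summand $U(-i)[-j]$, which proves (2).

Under Ekedahl's equivalence \cite[II.5.3 and III.4]{Ek3}, an $F$-crystal with its Nygaard filtration, placed in degree $n$, corresponds to a bounded coherent complex. The Hodge numbers of this complex lie in total degree $n$, and $h^{i,n-i}$ is the multiplicity of the Hodge slope $i$. If the Hodge slopes lie in $[0,n]$, the complex is admissible. Theorem~\ref{main} in dimension $n+1$ gives (3).
\end{proof}

\end{document}
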